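\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bs{\backslash}
\def\bC{\mathbb{C}}\def\bQ{\mathbb{Q}}\def\bR{\mathbb{R}}\def\bZ{\mathbb{Z}}
\def\bfG{\mathbf{G}}\def\bfL{\mathbf{L}}\def\bfe{\mathbf{e}}
\def\fg{\mathfrak{g}}\def\fz{\mathfrak{z}}\def\fu{\mathfrak{u}}
\def\fn{\mathfrak{n}}\def\fm{\mathfrak{m}}
\def\cZ{\mathcal{Z}}\def\cT{\mathcal{T}}\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}\def\cI{\mathcal{I}}\def\cC{\mathcal{C}}
\def\sA{\mathsf{A}}\def\sJ{\mathsf{J}}
\def\olB{\overline B}\def\olphi{\overline{\Phi}}\def\olwp{\overline{\wp}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
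\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ord}{ord}
\def\toric{\mathrm{toric}}\def\torus{\mathrm{torus}}

\begin{document}

\title{Projective toroidal compactifications of mixed period images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an admissible variation of mixed Hodge structures over a quasi-projective variety, we subdivide its monodromy cones so that the period image and the classes of nilpotent orbits at infinity together form a projective variety. There is no condition on the monodromy group, no Stein factorization, and no finite ambiguity at the boundary. The polarization is built from the Griffiths bundle, the theta bundle and a boundary divisor.
\end{abstract}

\maketitle

% ---------------------------------------
\section{Introduction}\label{Sec01}
% ---------------------------------------

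\subsection{Motivation}

The cohomology of a family of algebraic varieties defines, over a Zariski open subset $B$ of the base, a period map $\Phi:B\to\Gamma\bs D$. Smooth projective fibers give pure period maps. Open or singular fibers, and families of algebraic cycles, give mixed ones. The problem of completing $\Phi$ in a Hodge-theoretically meaningful way goes back to Griffiths \cite[Sec.~9]{Gri70a}.

What survives of $\Phi$ at infinity is a nilpotent orbit, and the model solution is the toroidal compactification of a pure or mixed Shimura variety. It has three features:
\begin{enumerate}
\item the space being compactified is the period image itself;
\item a boundary point is the same thing as a $\Gamma$-class of nilpotent orbits;
\item the compactification is projective for a suitable choice of cones.
\end{enumerate}
For pure period maps, Deng and Tsimerman \cite{DT25} compactified the Stein factorization of $\Phi$ and obtained (2) up to finite data. They conjectured (3) for their space, and Liu and Shen \cite{LS26} have recently proved this conjecture.

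\subsection{The main result}

We obtain all three features, for mixed as well as pure period maps. The precise form of the following statement is Theorem \ref{Thm:main}.

\begin{theorem}\label{Thm:informal}
Let $\Phi:B\to\Gamma\bs D$ be an admissible mixed period map, and let $\wp$ be the closure of its image. There are projective completions $\olB$ of $B$ and $\olwp$ of $\wp$ such that $\Phi$ extends to a morphism $\olphi:\olB\to\olwp$. Two points of $\olB$ have the same image if and only if their nilpotent orbits, taken with respect to a suitable subdivision of the monodromy cones, are $\Gamma$-conjugate.
\end{theorem}

There are two main steps. First, up to local monodromy, only finitely many elements of $\Gamma$ can match nilpotent orbits which actually occur at the boundary of $B$. We construct a fan compatible with these elements, and show that this is enough to make the set of orbits a compact complex space.

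Second, we add to each monodromy cone one more ray $N_0$, the monodromy around the zero section of the inverse theta bundle. The enlarged cones define \emph{pure} nilpotent orbits in an auxiliary representation. From Hodge norms we build a strictly concave function on them which is continuous across all faces. The germ along $N_0$ of a piecewise linear approximation of this function gives the polarization.

\subsection{Structure of the paper}

Section \ref{Sec02} contains the statements and the comparison with earlier work, and Section \ref{Sec03} lists the results from Hodge theory that we use. Stable fans are introduced in Section \ref{Sec04}, and the analytic structure is built in Section \ref{Sec05}. Sections \ref{Sec06} and \ref{Sec07} construct the polarization, whose ampleness is proved in Section \ref{Sec08}. The existence of stable fans is postponed to Section \ref{Sec09}.

% ---------------------------------------
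\section{Background and the main results}\label{Sec02}
% ---------------------------------------

\subsection{Overview}

\subsubsection{The classical cases}
Projective toroidal compactifications were constructed in \cite{AMRT10} for locally symmetric varieties, and by Pink \cite{Pin90} for mixed Shimura varieties. In both cases one compactifies the whole of $\Gamma\bs D$, using a $\Gamma$-invariant fan.

\subsubsection{General period maps}
Kato, Nakayama and Usui \cite{KU09,KNU13} attach to a $\Gamma$-compatible weak fan a logarithmic manifold of nilpotent orbits. Their theory completes $\Phi$ provided a weak fan containing its monodromy cones is given. Deng and Robles \cite{DR23} studied this condition for $\dim B=2$.

Let $\hat B$ be a smooth projective completion of $B$ with simple normal crossing (SNC) boundary. Deng and Tsimerman replace the weak fan by a \emph{combinatorial monodromy complex} (CMCX). This is a finite rational fan on the monodromy cone of each stratum of $\hat B$, compatible with the inclusions between these cones. A logarithmic modification $\olB\to\hat B$ is \emph{compatible} with it if each monodromy cone of $\olB$ lies in a cone of the complex.

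\begin{theorem}[{\cite[Thm.~2.8]{DT25}}]
If $\Phi$ is pure, its Stein factorization $B\to\wp'$ extends to a morphism from a compatible $\olB$ onto a compact normal algebraic space, whose points record nilpotent orbits up to finite data.
\end{theorem}

\begin{theorem}[{\cite[Thm.~0.1]{LS26}}]
If $\Phi$ is pure, the CMCX can be chosen so that this completion of $\wp'$ is projective.
\end{theorem}

\subsection{Main results}

Fix a CMCX and a compatible $\olB$. For $b\in\olB$, let $\tau_b$ be the smallest cone of the complex containing the monodromy cone at $b$. Let $F_b$ be a limit Hodge filtration and put $\cZ_b=\exp(\tau_{b,\bC})F_b$. Define
\[
\olphi(b):=\Gamma\cdot(\tau_b,\cZ_b),\qquad \olwp:=\{\olphi(b)\ :\ b\in\olB\}.
\]
So far $\olwp$ is only a set of $\Gamma$-classes of nilpotent orbits.

\begin{theorem}\label{Thm:main}
Let $\Phi:B\to\Gamma\bs D$ be the period map of an admissible graded-polarized integral variation of mixed Hodge structures on a smooth quasi-projective variety. Here $\Gamma$ is any subgroup of $\bfG(\bZ)$ containing the monodromy. Fix an SNC completion $\hat B$ and finite rational subdivisions of its monodromy cones.

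There is a CMCX $\cT$ refining these subdivisions such that, for every smooth projective SNC logarithmic modification $\olB$ compatible with $\cT$, the set $\olwp$ is a reduced projective variety with the following properties.
\begin{enumerate}
\item The map $\olphi:\olB\to\olwp$ is a morphism. The classes with zero cone form a dense Zariski open subset, which is the closure $\wp$ of $\Phi(B)$ in $\Gamma\bs D$ with its reduced analytic structure.
\item If $\Gamma$ is neat, $\olwp$ is locally a closed subspace of the Kato--Nakayama--Usui charts of Section \ref{Sec:charts}.
\item If $\Gamma$ is neat, then for $m\gg0$ the class
\[
m\Lambda+\Theta-\sum_j h(N_j)Z_j
\]
is the pullback of an ample $\bQ$-line bundle on $\olwp$. Here $\Lambda$ is the Griffiths bundle, $\Theta$ is the extended theta bundle of Section \ref{Sec:theta}, the $Z_j$ are the boundary divisors of $\olB$ with monodromy logarithms $N_j$, and $h$ is a function which is rational and linear on each cone of $\cT$.
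\end{enumerate}
\end{theorem}

For general $\Gamma$, the variety $\olwp$ is a finite quotient of the one at neat level.

\begin{remark}
A choice of subdivision cannot be avoided. Already in the pure case, some complexes give non-projective completions \cite[Sec.~4]{LS26}.
\end{remark}

The construction is functorial up to refinement.

\begin{corollary}\label{Cor:functorial}
Let $\Phi_i:B_i\to\Gamma_i\bs D_i$, $i=1,2$, be as in Theorem \ref{Thm:main}, and let $f:B_1\to B_2$ be a morphism. Suppose that the pullback of the second variation is induced from the first by a $\bQ$-homomorphism $\bfG_1\to\bfG_2$ taking $\Gamma_1$ into $\Gamma_2$ and an equivariant map $\check D_1\to\check D_2$. For any completion $\olwp_2$ constructed below, one can choose $\olwp_1$ so that $f$ induces a morphism $\olwp_1\to\olwp_2$.
\end{corollary}

For instance, passing to $\gr^W$, the period image of an admissible normal function has a completion by nilpotent orbits which is projective over such a completion of the underlying pure period image.

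\subsection{Applications and related works}

\subsubsection{Comparison with \cite{DT25} and \cite{DR23}}
The Stein factorization of $\olphi$ contracts the connected components of the loci of constant nilpotent orbit. It is finite over $\olwp$, hence projective, so we obtain the mixed form of \cite[Conj.~2.12]{DT25}. That the Stein factorization might be avoidable is suggested in \cite[Sec.~2.3.2]{DT25}. The use of Siegel sets to control overlaps of cones comes from \cite{DR23}. Our Section \ref{Sec09} shares with \cite[Secs.~8--9]{DT25} an induction on the dimension of overlaps followed by a barycentric subdivision.

\subsubsection{Comparison with \cite{LS26}}
Liu and Shen construct, from Lefschetz determinants, a boundary divisor which is ample over the Baily--Borel compactification of \cite{BFMT25}. They also treat certain non-normal images whose non-normal locus is proper. Sections \ref{Sec:PL} and \ref{Sec:fibers} below have the same outline as their argument: a concave envelope, supporting forms which are positive on brackets, and an induction with the Nakai--Moishezon criterion. The underlying relation between extension data and normal bundles is due to Green, Griffiths and Robles \cite{GGR25}.

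In the mixed case, Lefschetz determinants depend only on $\gr^WN$. Moreover $\wp$ may contain complete curves on which $\Lambda$ and all boundary divisors are trivial. Sections \ref{Sec06}, \ref{Sec:y} and \ref{Sec:glue} overcome these two difficulties. The idea of placing a mixed nilpotent orbit inside a pure one with one more variable is due to Kato, Nakayama and Usui \cite{KNU08,KNU22}, who carry it out locally on the base.

\subsubsection{Quasi-projectivity of period images}
Restricting to $\wp$, we recover the quasi-projectivity of reduced pure and mixed period images, due to Bakker, Brunebarbe and Tsimerman \cite{BBT23a,BBT23b}. The theta bundle is taken from \cite{BBT23b}, and rests on the biextensions of \cite{Hai90,BP19}. Our proof uses neither o-minimal GAGA nor the theorems of \cite{BFMT25,DR23,DT25,LS26}.

% ---------------------------------------
\section{Hodge theory background}\label{Sec03}
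% ---------------------------------------

\subsection{Basic settings}

Fix a lattice $V_\bZ$, a weight filtration $W$ on $V=V_\bQ$, and polarization forms on $\gr^WV$. Let $\bfG$ be the automorphism group of these data and $\fg$ its Lie algebra. Let $D$ be the period domain, an open subset of the $\bfG(\bC)$-homogeneous space $\check D$. We write $\gamma N$ for $\mathrm{Ad}_\gamma N$.

Cones are closed rational polyhedral cones in real vector spaces. We write $\sigma^\circ$ for the relative interior of $\sigma$, and $\langle\sigma\rangle$ and $\sigma_\bC$ for its real and complex spans. A monodromy cone may contain a line, but the cones of a fan do not.

Near a point of $\hat B$ with boundary $q_1\cdots q_k=0$, a lift of $\Phi$ has the form
\begin{equation}\label{Eqn:local}
\exp\Big(\sum_j z_jN_j\Big)\psi,\qquad z_j=\frac{\log q_j}{2\pi i}.
\end{equation}
Here $N_j$ is the logarithm of the unipotent part of the monodromy. The map $\psi$ to $\check D$ is holomorphic after extracting $m$-th roots of the $q_j$, where $m$ is the common order of the semisimple parts \cite{Sch73,Kas86}. For a point $b$ at which exactly the $q_j$ with $j\in I$ vanish, put
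\[
\sigma_b=\sum_{j\in I}\bR_{\ge0}N_j,\qquad F_b=\exp\Big(\sum_{j\notin I}z_j(b)N_j\Big)\psi(b).
\]
The pair $(\sigma_b,\exp(\sigma_{b,\bC})F_b)$ is well defined up to $\Gamma$. If $b'$ maps to $b$ under a morphism of SNC pairs, substitution in \eqref{Eqn:local} gives
\begin{equation}\label{Eqn:pullback}
\sigma_{b'}^\circ\subset\sigma_b^\circ,\qquad F_{b'}\in\exp(\sigma_{b,\bC})F_b.
\end{equation}

\subsection{Nilpotent orbits}

Let $\sigma$ be generated by commuting nilpotent elements $N_j\in\fg$, and let $F\in\check D$. The pair $(\sigma,F)$ \emph{generates a nilpotent orbit} if $\sigma\subset F^{-1}\fg$, if $\exp(\sum z_jN_j)F\in D$ for $\operatorname{Im}z_j\gg0$, and if the relative weight filtration $M(N,W)$ exists for all $N\in\sigma$. This holds for $(\sigma_b,F_b)$. It passes to subcones meeting $\sigma^\circ$, to tensor constructions and to subquotient variations. An arbitrary subcone of $\sigma$ generates a nilpotent orbit with $e^{iN}F$, for $N$ deep in $\sigma$.

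\begin{theorem}[\cite{CK82,CKS86,Kas86}]\label{Thm:Kashiwara}
Suppose $(\sigma,F)$ generates a nilpotent orbit, and let $\rho$ be a face of $\sigma$.
\begin{enumerate}
\item The filtration $M(\rho):=M(N,W)$ does not depend on $N\in\rho^\circ$, and $M(\sigma)=M(N,M(\rho))$ for $N\in\sigma^\circ$.
\item $(M(\sigma),F)$ is a mixed Hodge structure. The elements of $\sigma$ have type $(-1,-1)$, and $M(\rho)$ is a filtration by mixed Hodge substructures.
\item A rational $N\in\rho^\circ$ canonically determines rational bilinear forms on $\gr^{M(\rho)}V$, independently of $F$. The pair $(\sigma,F)$ generates a nilpotent orbit for the weight filtration $M(\rho)$ and these forms.
\end{enumerate}
\end{theorem}

Write $M=M(\sigma)$ and let $\fz\subset\fg$ be the centralizer of $\sigma$, a mixed Hodge substructure. For $N\in\sigma^\circ$ and $j>k$, the map $N:\gr^M_jW_k\to\gr^M_{j-2}W_k$ is injective. Hence
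\begin{equation}\label{Eqn:kernel}
\fz\cap W_k\fg\subset M_k\fg .
\end{equation}
Decomposing into Deligne types, one also sees that the tangent space at $F$ to $\{F':\sigma\subset F'^{-1}\fg\}$ is $\fz_\bC/F^0\fz$.

We call a nilpotent orbit \emph{pure} if it is a direct sum of polarized pure ones, possibly of different weights. We then write $Q$ for the polarization and $W(N)$ for the monodromy filtration centered at $0$.

\begin{theorem}[\cite{CKS86,Kas85}]\label{Thm:pure}
In the pure case the following hold.
\begin{enumerate}
\item A pair with $\sigma\subset F^{-1}\fg$ generates a nilpotent orbit if and only if $W(N)$ is constant on $\sigma^\circ$, defines with $F$ a mixed Hodge structure after the usual shift, and satisfies $i^{p-q}Q(u,N^k\bar u)>0$ for nonzero primitive $u\in\gr_k^{W(N)}$ of type $(p,q)$.
\item The weight filtrations of a chain of faces have a common splitting. If $e\ne0$ has degree $l_j$ for $W(N_1+\dots+N_j)$ in such a splitting, its Hodge norm at $\exp(i\sum t_jN_j)F$ satisfies
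\[
\|e\|^2\asymp (t_1/t_2)^{l_1}\cdots(t_{k-1}/t_k)^{l_{k-1}}t_k^{l_k}\qquad(t_1\ge\dots\ge t_k\gg0).
\]
\end{enumerate}
\end{theorem}

One may always replace $F$ by a filtration for which the limit is split over $\bR$. Suppose this is done, and let $N\in\sigma^\circ$. If $e$ is real of type $(p,p)$ and weight $-d$, and $Ne=0$, then $e$ lies in a summand isomorphic to $\Sym^d$ of the standard $\mathrm{SL}_2$-orbit, up to twist. Therefore
\begin{equation}\label{Eqn:norm}
\|e\|^2_{e^{iN}F}=c_d\,|Q(w,e)|\qquad\text{for any $w$ with }N^dw=e,
\end{equation}
where $c_d>0$ depends only on $d$.

\subsection{Finiteness and positivity}

Call a family of positive definite forms on a rational vector space \emph{reduced} if there are a constant $C$ and finitely many rational bases such that each member $g$ satisfies, in one of these bases,
\[
|g(e_i,e_j)|\le Cg(e_i)\ \ (\text{all }i,j),\qquad g(e_i)\le Cg(e_{i+1}),\qquad \prod_i g(e_i)\le C\det g.
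\]
The last condition makes $g$ comparable with its diagonal part. Using echelon bases, it follows that the restriction of a reduced family to a rational subspace is reduced. By Siegel's theorem \cite[\S4]{Bor69}, only finitely many isomorphisms between two lattices take some member of one reduced family to some member of another.

A \emph{strip} is a region in \eqref{Eqn:local} on which the $\operatorname{Re}z_j$ are bounded and which lies over a relatively compact subset of the polydisk.

\begin{theorem}\label{Thm:strip}
On a strip, the Hodge forms on $\gr^WV$ form a reduced family \cite[Thm.~1.5 and its proof]{BKT20}. The $\mathfrak{sl}_2$-splitting of $W$, a real splitting depending $\bfG(\bR)$-equivariantly on the point of $D$, is bounded \cite[(2.34)]{BP13}.
\end{theorem}

These two statements are combined in the same way in \cite{BBKT24}.

\begin{theorem}[\cite{BPS10}]\label{Thm:BPS}
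For an admissible graded-polarized integral variation on a quasi-projective manifold, the space of integral classes in $W_0\cap F^0$ with given self-pairing in $\gr^W_0$ is an algebraic variety, finite over the base.
\end{theorem}

Suppose the local monodromy is unipotent. The period map is proper if no nontrivial nonnegative combination of the $N_j$ at a boundary point vanishes \cite[\S2.2]{BBT23b}. The Griffiths bundle $\Lambda=\bigotimes_p\det F^p$ of the canonical extension depends only on $\gr^W$. It is nef, it is big if the period map of $\gr^W$ is generically immersive, and it is numerically trivial only if the lift of that map is constant \cite{Gri70b,CKS86}.

% ---------------------------------------
\section{Stable fans and monodromy complexes}\label{Sec04}
% ---------------------------------------

\subsection{A finite subset of $\Gamma$}

For a subset $I$ of the boundary coordinates, let $\Phi_I$ be the map obtained from \eqref{Eqn:local} by setting $q_j=0$ for $j\in I$ inside $\psi$. It is horizontal and has the same nilpotent orbit at the origin as $\Phi$. By \cite[Thm.~2.8]{CK89} applied to $\gr^W$, it takes values in $D$ on a smaller polydisk, and it is admissible there.

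Cover $\hat B$ by finitely many polydisks $U_\alpha$, each relatively compact in one on which all the maps $\Phi_{\alpha,I}$ are period maps. Fix a lift on each $U_\alpha$, and use it to represent $(\sigma_b,F_b)$ for $b\in U_\alpha$. Let $\sigma_\alpha$ be the cone at the center and $\Gamma_\alpha$ the group generated by the $\exp(mN_j)$. This group fixes $\sigma_\alpha$ pointwise.

\begin{lemma}\label{Lem:S}
There is a finite set $S=S^{-1}\subset\Gamma$ containing $1$ with the following property. Let $b\in U_\alpha$, $b'\in U_\beta$ and $\gamma\in\Gamma$. If $\gamma\sigma_b^\circ$ meets $\sigma_{b'}^\circ$ and $\gamma\exp(\sigma_{b,\bC})F_b$ meets $\exp(\sigma_{b',\bC})F_{b'}$, then $\gamma\in\Gamma_\beta S\Gamma_\alpha$.
\end{lemma}

\begin{proof}
Let $\Omega\subset D$ be the union of the images of the strips $0\le\operatorname{Re}z_j\le m$ under all the $\Phi_{\alpha,I}$. Put $S=\{\gamma\in\Gamma:\gamma\Omega\cap\Omega\neq\emptyset\}$. By Theorem \ref{Thm:strip} and Siegel's theorem, the elements of $S$ induce finitely many automorphisms of $\gr^WV$. Each also takes a splitting of $W$ in a fixed bounded set to another one. So $S$ is bounded, and hence finite.

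Choose $N\in\sigma_b^\circ$ and $F\in\exp(\sigma_{b,\bC})F_b$ whose $\gamma$-translates lie in the corresponding sets for $b'$. For $y\gg0$, the point $e^{iyN}F$ is a value of some $\Phi_{\alpha,I}$, so it lies in $\Gamma_\alpha\Omega$. In the same way $\gamma e^{iyN}F\in\Gamma_\beta\Omega$.
\end{proof}

\subsection{Definition of stable fans}

Let $K=\bigcup_\alpha\sigma_\alpha\subset\fg_\bR$. Give $K$ the equivalence relation generated by $N\sim\gamma N$ for $\gamma\in S$ and $N,\gamma N\in K$.

\begin{definition}
A finite rational fan $\Sigma$ with support $K$ is \emph{stable} if every $\sigma_b$ is a union of its cones, and if $\gamma\tau\in\Sigma$ whenever $\tau\in\Sigma$, $\gamma\in S$ and $\gamma\tau^\circ\cap K\ne\emptyset$.
\end{definition}

\begin{theorem}\label{Thm:fan}
Given finitely many cones in $K$, there is a stable simplicial fan in which each of them is a union of cones.
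\end{theorem}

This is proved in Section \ref{Sec09}. By Lemma \ref{Lem:S} with $b=b'$, the subdivision which a stable fan induces on $\sigma_b$ does not depend on the chart. So a stable fan defines a CMCX. Pulling it back to the cone complex of $\hat B$ and refining gives compatible smooth projective modifications $\olB$ \cite{KKMS73}.

If $b\in\olB$ lies over $\hat b\in\hat B$, then $\sigma_b^\circ\subset\tau_b^\circ\subset\sigma_{\hat b}^\circ$ by \eqref{Eqn:pullback}. Thus $(\tau_b,F_b)$ generates a nilpotent orbit, and $\cZ_b\subset\exp(\sigma_{\hat b,\bC})F_{\hat b}$. Lemma \ref{Lem:S} and stability now give the weak fan condition for the orbits that occur on $\olB$.

\begin{prop}\label{Prop:weak}
Let $b,b'\in\olB$ lie over $U_\alpha$, $U_\beta$, and let $\gamma\in\Gamma$. If $\gamma\tau_b^\circ$ meets $\tau_{b'}^\circ$ and $\gamma\cZ_b$ meets $\cZ_{b'}$, then $\gamma\in\Gamma_\beta S\Gamma_\alpha$ and $\gamma(\tau_b,\cZ_b)=(\tau_{b'},\cZ_{b'})$. \qed
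\end{prop}

In particular, a function on $K$ which is constant on equivalence classes gives a well-defined function on the cone of every representative of a point of $\olwp$.

% ---------------------------------------
\section{Local charts and the analytic structure}\label{Sec05}
% ---------------------------------------

Fix a stable fan and a compatible $\olB$. Choose a neat normal subgroup $\Gamma'\le\Gamma$ of finite index. Let $X\to\olB$ be a smooth projective SNC completion of the corresponding $\Gamma/\Gamma'$-cover of $B$, which may be disconnected. If $\Gamma$ is neat we take $\Gamma'=\Gamma$ and $X=\olB$.

Each $x\in X$ has a nilpotent orbit $(\tau_x,\cZ_x)$, whose $\Gamma'$-class we denote by $\nu(x)$. Put $Y=\nu(X)$. By \eqref{Eqn:pullback}, $Y$ is the set of all $\Gamma'$-classes lying over $\olwp$. From now on the $Z_j$ denote the boundary divisors of $X$.

\subsection{Kato--Nakayama--Usui charts}\label{Sec:charts}

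We recall the local models of \cite{KU09,KNU13}. Let $(\tau,\cZ)$ represent $\nu\in Y$. The lattice $L_\tau=\{u\in\langle\tau\rangle:e^u\in\Gamma'\}$ defines an affine toric variety $\toric_\tau$, with exponential map $\bfe:\tau_\bC\to\torus_\tau$ and a distinguished point $0_\rho$ for each face $\rho$. The group $\tau_\bC$ acts on $\toric_\tau\times\check D$ by
\[
u\cdot(q,F)=(\bfe(u)q,\,e^{-u}F).
\]
It acts simply transitively on $\{0_\tau\}\times\cZ$, because it is unipotent and $\tau_\bC\cap F^0\fg=0$.

Let $(O_\nu,o)$ be the germ of the local quotient along this orbit. It is represented by the product of $\toric_\tau$ with any slice transverse to $\cZ$. A point $(\bfe(z)0_\rho,F')$ of it determines the pair $(\rho,\exp(z+\rho_\bC)F')$. If this pair represents $\nu'\in Y$, the germ of $O_\nu$ at that point is canonically $O_{\nu'}$.

\begin{lemma}\label{Lem:stabilizer}
The stabilizer of $(\tau,\cZ)$ in $\Gamma'$ is $\exp L_\tau$. It acts trivially on $O_\nu$.
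\end{lemma}

\begin{proof}
An element $\gamma$ of the stabilizer permutes the rays of $\tau$, so by neatness it centralizes $\tau$. Write $\gamma F=e^uF$ with $F\in\cZ$ and $u\in\tau_\bC$. Then $\gamma$ is an automorphism of the polarized integral Hodge structure $\gr^{M(\tau)}V$, so by neatness it acts trivially there. Now $\log\gamma-u\in F^0\fg$. The image of $\log\gamma$ in $M_{-1}\fg/\langle\tau\rangle$ is real and lies in $F^0$, and it vanishes because the weights are negative. Finally, for $u\in L_\tau$ the element $e^{-u}\in\Gamma'$ acts as $u\in\tau_\bC$ does.
\end{proof}

So $O_\nu$ depends only on $\nu$. For $x\in X$, formula \eqref{Eqn:local} in coordinates centered at $x$ defines a canonical holomorphic germ
\[
\kappa_x:(X,x)\to(O_{\nu(x)},o),\qquad q\mapsto\Big[\bfe\Big(\sum z_jN_j\Big),\ \psi(q)\Big].
\]
For $x'$ near $x$, the point $\kappa_x(x')$ determines $\nu(x')$, and the germ of $\kappa_x$ at $x'$ is $\kappa_{x'}$.

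\subsection{The equivalence relation is closed}

\begin{prop}\label{Prop:closed}
Suppose $x_n\to x$ and $x_n'\to x'$ in $X$, with $\nu(x_n)=\nu(x_n')$. Then $\nu(x)=\nu(x')$, and $\kappa_x(x_n)=\kappa_{x'}(x_n')$ for $n\gg0$.
\end{prop}

\begin{proof}
For a connected open stratum of $X$ with cone $\tau$, let $P$ be the product of $\torus_\tau$ with the fiber product of the punctured normal bundles of the divisors containing the stratum. By Theorem \ref{Thm:Kashiwara}, the limit filtrations, translated by $\exp\tau_\bC$, form an admissible variation on $P$ with weight filtration $M(\tau)$. We polarize it using the sum $v_\tau$ of the primitive generators of $\tau$. Over a point $x''$ of the stratum, its Hodge filtrations run through $\cZ_{x''}$.

For two strata, let $\cI$ be the space of triples $(p_1,p_2,\gamma)$, where $p_i\in P_i$ and $\gamma$ is an isomorphism of fibers which lies in $\Gamma'$ and preserves the cones and the Hodge filtrations. Such a $\gamma$ preserves the graded polarizations. It is therefore an integral Hodge class in the variation $\Hom$ on $P_1\times P_2$, with self-pairing $\dim V$. The remaining conditions on $\gamma$ are locally constant. By Theorem \ref{Thm:BPS}, $\cI$ is algebraic.

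The images of the finitely many spaces $\cI$ in $X\times X$ make up the relation $\nu(x_1)=\nu(x_2)$. Let $\overline\cI$ be a projective SNC completion of a resolution of $\cI$ on which the two projections $\pi_1,\pi_2$ to $X$ are morphisms. By compactness it is enough to show, for $r\in\overline\cI$ and $r_i=\pi_i(r)$, that $\nu(r_1)=\nu(r_2)$ and that $\kappa_{r_1}\pi_1=\kappa_{r_2}\pi_2$ near $r$.

Take coordinates $s$ at $r$, and put $\zeta_k=\log s_k/2\pi i$ for the boundary coordinates. The torus coordinates on $P_i$, and the boundary coordinates at $r_i$ which do not vanish on the stratum, pull back to monomials times units. Hence the two pulled back period maps have the form
\[
\exp\Big(\sum_k\zeta_kA_{ik}\Big)F_i(s),\qquad F_i\text{ holomorphic},\quad F_i(0)\in\cZ_{r_i}.
\]
If $\tau_i$ is the cone of the $i$-th stratum, then $\sum_kA_{ik}+tv_{\tau_i}\in\tau_{r_i}^\circ$ for $t\gg0$, and
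\[
\kappa_{r_i}\pi_i(s)=\Big[\bfe\Big(\sum_k\zeta_kA_{ik}\Big)0_{\tau_i},\ F_i(s)\Big].
\]
The isomorphism $\gamma$ is flat, so $\gamma A_{1k}=A_{2k}$. Consequently $\gamma F_1(s)=F_2(s)$, and also $\gamma v_{\tau_1}=v_{\tau_2}$. Proposition \ref{Prop:weak} gives $\gamma(\tau_{r_1},\cZ_{r_1})=(\tau_{r_2},\cZ_{r_2})$, and the last formula gives the equality of germs.
\end{proof}

\subsection{Construction of the analytic structure}

\begin{theorem}\label{Thm:analytic}
The set $Y$ is a reduced compact complex space, locally closed in the charts $O_\nu$, and $\nu:X\to Y$ is holomorphic. The locus $\tau=0$ is the closure of the period image in $\Gamma'\bs D$. The group $\Gamma/\Gamma'$ acts holomorphically on $Y$.
\end{theorem}

\begin{proof}
By Proposition \ref{Prop:closed}, the quotient topology on $Y$ is Hausdorff and each fiber $X_\nu$ is compact. The same proposition shows that for $x\in X_\nu$ the germ $\kappa_x$ sends nearby points of $X_\nu$ to $o$. Hence these germs glue to a map $\kappa:U\to O_\nu$ on a neighborhood of $X_\nu$, with $\kappa^{-1}(o)=X_\nu$.

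Applying the proposition once more and shrinking $U$, we find that $\kappa$ and $\nu$ have the same fibers on $U$. Since $\kappa^{-1}(o)$ is compact and the relation is closed, we may shrink $U$ and $O_\nu$ so that $\kappa$ is proper and $U$ is saturated. Then the open set $\nu(U)$ is homeomorphic to $\kappa(U)$, which is analytic by Remmert's theorem. The reduced structures agree on overlaps, because the germ of $O_\nu$ at $\kappa(x')$ is $O_{\nu(x')}$, compatibly with $\kappa_{x'}$. The charts are $\Gamma$-equivariant.

The set $\{x:\tau_x=0\}$ is the complement of the divisors with $N_j\neq0$, and the period map extends to it. The extension is proper by the criterion of Section \ref{Sec03}, since no $\tau_x$ contains a line. This identifies the locus $\tau=0$.
\end{proof}

Being dominated by $X$, the space $Y$ is Moishezon. It is thus a proper algebraic space \cite{Art70}, and the Nakai--Moishezon criterion applies to it \cite[Thm.~3.11]{Kol90}.

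The bundle $\Lambda$ comes from an equivariant bundle on $\check D$. It descends to the charts, and by Lemma \ref{Lem:stabilizer} to $Y$. Let $h$ be a function on $K$ which is constant on equivalence classes, and rational and linear on each cone of the fan. In each chart a multiple of $h$ is a character of the torus. So $\sum h(N_j)Z_j$ is the pullback of a $\bQ$-Cartier divisor on $Y$.

% ---------------------------------------
\section{The theta bundle and pure nilpotent orbits}\label{Sec06}
% ---------------------------------------

\subsection{A central extension}

Choose a rational splitting of $W$ and a point $F_0\in D$ compatible with it. Then $\bfG=\bfL\ltimes\exp\bigoplus_{k\ge1}\fu_k$, where $\fu_k=\gr^W_{-k}\End V$ has an $\bfL$-invariant polarization $p_k$.

Let $\sJ=\bQ s\oplus\fu_1\oplus\bQ s'$, with $s$ of type $(0,0)$ and $s'$ of type $(-1,-1)$. Extend $p_1$ to a symplectic form $Q$ with $Q(s,s')=1$ and $s,s'\perp\fu_1$. The stabilizer of $s'$ in $\mathrm{Sp}(\sJ)$ is a central extension of $\mathrm{Sp}(\fu_1)\ltimes\fu_1$. The Lie algebra of the kernel is spanned by $N_0:s\mapsto s'$, and $N_0$ polarizes the split mixed Hodge structure $\sJ$. Pulling back along $\bfG\to\mathrm{Sp}(\fu_1)\ltimes\fu_1$ gives
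\[
1\to\exp(\bQ N_0)\to\tilde\bfG\to\bfG\to1 .
\]
The group $\tilde\bfG$ acts faithfully on $V\oplus\sJ$, and $\bfG$ acts on its Lie algebra $\tilde\fg$. The $\tilde\bfG(\bC)$-orbit $\cD$ of our filtration on $V\oplus\sJ$ is a torsor over $\check D$ under $\exp(\bC N_0)$.

\begin{lemma}\label{Lem:lift}
Suppose $(N_1,\dots,N_k,F)$ generates a nilpotent orbit. Then any rational lifts $\tilde N_j\in\tilde\fg$ and any lift $\tilde F\in\cD$ generate, together with $N_0$, a nilpotent orbit on $V\oplus\sJ$.
\end{lemma}

\begin{proof}
Since $N_0\in\tilde F^{-1}$, the lifts lie in $\tilde F^{-1}$. Their brackets lie in $\bQ N_0\cap\tilde F^{-2}=0$. Positivity only concerns $\gr^W$, so it remains to find the relative weight filtration on $\sJ$ of an element $\tilde N$ of the cone.

The module $\sJ/\bQ s'$ is a subquotient of $\End V$, with $s$ corresponding to the grading of $W$, so it is admissible. On $\fu_1$ we have $M_{-2}=W(N)_{-1}\subset\operatorname{im}N$. Hence after changing $s$ by an element of $\fu_1$, we may assume that $\tilde Ns$ is a multiple of $s'$. Then $\sJ$ is the sum of the span of $s,s'$ and its orthogonal complement, which is pure. The relative filtration exists on both summands.
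\end{proof}

\subsection{An auxiliary representation}

\begin{prop}\label{Prop:rep}
There is a graded representation $V^\sharp$ of $\tilde\bfG$ with an invariant symmetric form, such that $N_0$ polarizes its mixed Hodge structure at every point of $\cD$ over $D$, and such that the kernel of $\tilde\fg$ on
\[
V^+:=V^\sharp\oplus\gr^WV
\]
is $W_{-3}\tilde\fg$.
\end{prop}

\begin{proof}
Write $\fn=W_{-1}\tilde\fg/W_{-3}\tilde\fg=\fu_1\oplus\fu_2\oplus\bQ N_0$, where $\fu_2$ is lifted so as to act by zero on $\sJ$. Let $\sA=\sA_0\oplus\dots\oplus\sA_4$ be the quotient of the enveloping algebra of $\fn$ by the weights $\le-5$, with $\sA_j$ of weight $-j$. We let $\fn$ act by left multiplication and $\bfL$ by conjugation. Let $*$ be the anti-involution equal to $-1$ on $\fn$.

We define two functionals on $\sA_4$, extended by zero. The first is $\lambda_0(a)=Q(s^2,as^2)$, computed in $\Sym^2\sJ$. For the second, decompose $\sA_4$ by symmetrization according to the degrees in $\fu_1$, $\fu_2$ and $N_0$. Let $\lambda_1$ be $-p_2$ on $\Sym^2\fu_2$ and zero on the other summands. Both functionals are invariant under $\bfL$ and $*$. Therefore
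\[
Q_\epsilon(a,b)=(\lambda_0+\epsilon\lambda_1)(a^*b)
\]
is symmetric and $\tilde\bfG$-invariant. Let $V^\sharp$ be the quotient of $\sA$ by its radical, for a small rational $\epsilon>0$.

Write $\sA_2=\sA_2'\oplus\fu_2$, with $\sA_2'=\Sym^2\fu_1\oplus\bQ N_0$. The map $a\mapsto as^2$ identifies $\sA_0$, $\sA_1$, $\sA_2'$ with the parts of $\Sym^2\sJ$ of weights $0,-1,-2$, and $N_0$ polarizes $\Sym^2\sJ$. Since $\lambda_1(N_0\sA_2)=0$, the forms $Q_\epsilon(a,N_0^{2-j}b)$ on $\sA_j$ for $j=0,1$ do not depend on $\epsilon$. Nor does the orthogonal complement of $N_0$ in $\sA_2'$, on which $Q_\epsilon$ remains a polarization for small $\epsilon$. The summand $\fu_2$ is orthogonal to $\sA_2'$ and carries the polarization $\epsilon p_2$.

It follows that $\sA_j$ injects into $V^\sharp$ for $j\le2$, and that $N_0^{2-j}$ maps it isomorphically onto the dual piece of weight $j-4$. The primitive parts are polarized at $F_0$, hence everywhere by homogeneity. Finally $\fn$ acts faithfully, because $x\cdot1=x$.
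\end{proof}

The grading extends $V^\sharp$ to a representation of the group generated by $\tilde\bfG$ and the weight cocharacter of $V\oplus\sJ$. So $V^\sharp$ is a subquotient of a sum of tensor constructions on $V\oplus\sJ$, and Lemma \ref{Lem:lift} gives a mixed nilpotent orbit on it.

We now use \cite[Prop.~3.5]{KNU22}, a consequence of the mixed $\mathrm{SL}_2$-orbit theorem of \cite{KNU08}. It concerns commuting infinitesimal isometries $N_0,\tilde N_1,\dots,\tilde N_k$. If the $\tilde N_j$ and $\tilde F$ generate a mixed nilpotent orbit for the shifted filtration $W(N_0)$, whose primitive parts are polarized by $N_0$, then $N_0$ and the $\tilde N_j+aN_0$ generate a pure nilpotent orbit with $\tilde F$ for $a\gg0$.

\begin{corollary}\label{Cor:pure}
Let $c\subset\sigma_\alpha$ be a cone with generators $N_j$. For $a\gg0$, the cone $c^+$ generated by $N_0$ and the $\tilde N_j+aN_0$ has the following property. Whenever $(c,F)$ generates a nilpotent orbit, $(c^+,\tilde F)$ generates a pure nilpotent orbit on $V^+$. Nonzero elements of type $(-1,0)$ or $(-1,-1)$ in the centralizer $\tilde\fz\subset\tilde\fg$ of $c^+$ act nontrivially on $V^+$.
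\end{corollary}

\begin{proof}
Choose $a$ for one $F$. Then $W(N)$ is constant on the interior of $c^+$. For any other $F$, some interior point polarizes, and therefore all do, since the Hodge--Riemann forms stay nondegenerate. Now apply Theorem \ref{Thm:pure}(1). The last assertion follows from Proposition \ref{Prop:rep} and \eqref{Eqn:kernel}.
\end{proof}

\subsection{Finiteness of overlaps}

Lift finitely many generators of $\bfG(\bZ)$ to $\tilde\bfG(\bQ)$ and adjoin $e^{N_0}$. The resulting group $\tilde\bfG_\bZ$ preserves lattices in the $W$-graded pieces of our representations. Being finitely generated, it preserves lattices in the representations themselves. Rescale $N_0$ so that the kernel of $\tilde\bfG_\bZ\to\bfG(\bZ)$ is $\exp(\bZ N_0)$.

\begin{lemma}\label{Lem:finite}
Let $c\subset\sigma_\alpha$ and $c'\subset\sigma_\beta$ be cones. The elements $\gamma\in\bfG(\bZ)$ with $\gamma\langle c\rangle=\langle c'\rangle$ and $\gamma c^\circ\cap c'^\circ\neq\emptyset$ induce only finitely many linear maps $\langle c^+\rangle\to\langle c'^+\rangle$.
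\end{lemma}

\begin{proof}
Choose an $\bR$-split limit filtration for $c^+$ on $V^+$. For $N$ in the interior of $c^+$, let $g_N$ be the Hodge form at the point $iN$ of this orbit, restricted to $\langle c^+\rangle\subset\End V^+_\bR$. By \eqref{Eqn:norm}, $g_N(X)=c_2|\tr(XX')|$, where $(\operatorname{ad}N)^2X'=X$. Thus $g_N$ depends only on $N$, is homogeneous in $N$, and is compatible with conjugation. By Theorem \ref{Thm:strip}, the $g_N$ form a reduced family. The same holds for $c'$.

If $N\in c^\circ$ and $\gamma N\in c'^\circ$, then for $t\gg0$ the element $\tilde N+tN_0$ and its $\gamma$-translate are interior to $c^+$ and $c'^+$. So $\gamma$ induces a lattice isomorphism taking a member of one reduced family to a member of the other. Siegel's theorem applies.
\end{proof}

\subsection{The extended theta bundle}\label{Sec:theta}

Fix a stable simplicial fan $\Sigma$. We call the primitive generators of its rays \emph{vertices}. Barycentric subdivision preserves stability. After doing it twice, we may assume:
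\begin{itemize}
\item a chain of identifications by elements of $S$ which takes a cone to itself is the identity on it;
\item $T:=K/\!\sim$ is the cone over a simplicial complex, so it is a union of faces of an orthant with coordinates $t_v$ indexed by its vertices;
\item every nonzero cone has the same relative weight filtration on $V\oplus\sJ$ as one of its vertices.
\end{itemize}

The stabilizer of a vertex $v$ in $\bfG(\bZ)$ acts by translations on the lifts of $v$ to $\tilde\fg$. By Lemma \ref{Lem:finite} this action has finite image, so it is trivial. We can therefore choose rational lifts $\tilde v$ compatibly with $S$. Extend $N\mapsto\tilde N$ linearly to each cone. After adding a large multiple of $N_0$ to all $\tilde v$, the cones
\[
\tau^+=\{t_0N_0+\tilde N\ :\ t_0\ge0,\ N\in\tau\}\qquad(\tau\in\Sigma)
\]
satisfy Corollary \ref{Cor:pure}. They form the complex $T^+=\bR_{\ge0}\times T$. We use the same notation for subcones of $\tau$.

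Let $Y$ be built from any stable refinement of $\Sigma$. The quotient $\cD/\exp(\bZ N_0)$ is a $\bfG(\bZ)$-equivariant $\bC^*$-torsor on $\check D$, where $e^{2\pi iz}$ acts as $e^{zN_0}$. Let $u\in\tau_\bC$ act on it by $e^{-\tilde u}$. Then it descends to each chart. For $u\in L_\tau$, the actions of $u$ and of $e^{-u}\in\Gamma'$ differ by a root of unity of bounded order. By Proposition \ref{Prop:weak} and Lemma \ref{Lem:stabilizer}, a power of the torsor thus descends to $Y$.

We let $-\Theta$ be the resulting $\bQ$-line bundle. A local frame of it on $X$ is a lift $\exp(\sum z_j\tilde N_j)\tilde\psi$ of \eqref{Eqn:local} to $\cD$.

% ---------------------------------------
\section{A concave function on the monodromy complex}\label{Sec07}
% ---------------------------------------

\subsection{Functions attached to two faces}\label{Sec:y}

Let $\tau$ be a cone of $T$. For a face $\rho$ of $\tau^+$, with weight filtration $W(\rho)$ on $V^+$, define its \emph{depth} by
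\[
\delta(\rho)=\sum_jj^2\dim\gr_j^{W(\rho)}V^+.
\]
Along a chain of faces choose commuting gradings $H_\rho$ splitting the $W(\rho)$. For $\rho\le\rho'$, Theorem \ref{Thm:Kashiwara}(1) shows that $H_{\rho'}-H_\rho$ has trace zero on each eigenspace of $H_\rho$. Hence
\begin{equation}\label{Eqn:trace}
\tr(H_\rho H_{\rho'})=\delta(\rho),\qquad \tr\big((H_{\rho'}-H_\rho)^2\big)=\delta(\rho')-\delta(\rho).
\end{equation}
In particular, nested faces of equal depth have the same filtration.

By the depth of $\tau$, or of a point of $\tau^\circ$, we mean $\delta(\tau^+)$. The zero cone has some depth $a_0>0$, and the depth of any other cone is the largest depth of its vertices. Let $n$ be the maximal depth. If $a$ is the depth of a face $\rho$ of $\tau$, put $W^a=W(\rho^+)$; this depends only on $a$. Let $W^0$ be the trivial filtration.

Let $a<b$ be two such indices, and put $d=b-a$. The space $V'=\gr^{W^a}V^+$ carries a pure nilpotent orbit for $\tau^+$, with summands $V'_i$ of a single weight. Let $W'$ be the filtration induced by $W^b$, centered at $0$ on each summand. Put
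\[
E=\bigotimes_{i,k}\ \bigwedge\nolimits^{\dim W'_kV'_i}V'_i,
\]
the product being over the nonzero proper steps. Let $e\in E$ be an integral generator of the line $\bigotimes\det W'_kV'_i$, and let $e^\vee$ be a primitive integral functional proportional to $Q(\cdot,e)$.

The vector $e$ is a Hodge class in the limit. It is killed by every nilpotent endomorphism of the $V_i'$ preserving $W'$. By \eqref{Eqn:trace}, its degree for the centered filtration induced by $W^c$, $c\ge a$, is
\begin{equation}\label{Eqn:degree}
-\tr\big((H_c-H_a)(H_b-H_a)\big)=-(\min(b,c)-a).
\end{equation}
So for $N$ interior to $\tau^+$, the vector $e$ has weight $-d$ and $e=N^dw$ for some $w$. Define
\[
f(N)=|e^\vee(w)|,\qquad y_{a,b}(N)=f(N)^{-1/d}.
\]
This does not depend on $w$, on the Hodge filtration or on the polarization. It is invariant under $\tilde\bfG_\bZ$, positive, and homogeneous of degree one.

We may compute on $\gr^{W(N)}E$, where $w\in\gr_d$ is unique and primitive, and normalize $Q$ so that $f=Q(w,N^dw)$. If $\sigma\ge\tau$ has the same depth as $\tau$, then $f$ is smooth on $\sigma^+$ near $N$, and
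\begin{equation}\label{Eqn:dlog}
(d\log y_{a,b})_N(X)=Q(w,N^{d-1}Xw)/Q(w,N^dw).
\end{equation}
We use this formula to extend the differential to all $X\in\gr^M_{-2}\tilde\fz$, where $M=M(\tau)$ and $\tilde\fz$ is the centralizer of $\tau^+$.

\begin{definition}
A \emph{model function} on $\tau^+$ is a sum $\sum_{j=1}^rc_j\sqrt{y_{b_{j-1},b_j}}$ with $c_j>0$ and $0=b_0<\dots<b_r=\delta(\tau^+)$.
\end{definition}

\begin{lemma}\label{Lem:model}
A model function has negative definite Hessian on the interior of $\tau^+$. Let $\ell$ be its differential at an interior point. If $(\tau,F)$ generates a nilpotent orbit, then $\ell(i[X,\bar X])>0$ for all nonzero $X\in\gr^M_{-1}\tilde\fz_\bC$ of type $(-1,0)$.
\end{lemma}

\begin{proof}
Consider first one function $y=y_{a,b}$. For primitive $u\in\gr_k$ of type $(p,q)$, write $|u|^2=i^{p-q}Q(u,N^k\bar u)$.

Let $X\in\langle\tau^+\rangle$, and differentiate along $N+tX$. The derivative $w'$ satisfies $N^dw'=-dN^{d-1}Xw$. It is primitive, because $N^{d+1}w'=-dXe=0$. The vector $u=Xw+\frac1dNw'\in\gr_{d-2}$ is primitive as well. All these vectors are real Hodge classes, and
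\begin{align*}
f'&=Q(w',N^dw),\\
f''&=2|w'|^2+d(d-1)Q(Xw,N^{d-2}Xw)=\tfrac{d+1}{d}|w'|^2+d(d-1)|u|^2.
\end{align*}
By Cauchy--Schwarz, $ff''\ge\frac{d+1}{d}f'^2$, which says that $y''\le0$. Hence $(\sqrt y)''\le0$. Equality forces $y'=y''=0$, so $f''=0$ and $Xw=0$.

Now let $X$ have type $(-1,0)$. Then $Xw\in\gr_{d-1}$ is primitive, since $N^dXw=Xe=0$. It has type $(p-1,p)$, so
\[
Q(w,N^{d-1}i[X,\bar X]w)=-iQ(Xw,N^{d-1}\bar Xw)+iQ(\bar Xw,N^{d-1}Xw)=2|Xw|^2 .
\]

In both cases it remains to show that $X=0$ if $Xw=0$ for every term of the model function. Identify $V^+_\bC$ with its graded space by Deligne's splitting. The vector $w$ is a multiple of $\mathsf we$, where $\mathsf w$ is the Weyl element of the $\mathrm{SL}_2$ attached to $N$ on $V'$. So $Xw=0$ implies that $X$ preserves the flag $\mathsf wW'$. This flag is opposite to $W'$, because $W'$ is self-dual and $Q(w,e)\ne0$. An endomorphism which strictly lowers a flag and preserves an opposite flag is zero. Thus if $X$ acts as zero on $\gr^{W^{b_j}}V^+$, it acts as zero on $\gr^{W^{b_{j-1}}}V^+$.

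Having negative weight, $X$ acts as zero on $\gr^{W^{b_r}}V^+$. By descending induction it acts as zero on $V^+$, and Corollary \ref{Cor:pure} gives $X=0$.
\end{proof}

For $a>a_0$, let $T_a\subset T$ be the open set on which some vertex of depth $a$ has positive coordinate, and put $T_{a_0}=T$. For $c>a_0$, define a continuous function on $T$ by
\[
x_c=\max\{t_v:\ v\text{ has depth}\ge c\},
\]
with $\max\emptyset=0$. For $a\ge a_0$ the function $y_{a,b}$ does not depend on $t_0$, so it is a function on $T_a\cap T_b$. The function $y_{0,a_0}$ is defined on $\{t_0>0\}\subset T^+$.

\begin{lemma}\label{Lem:cont}
These functions are continuous. For $a\ge a_0$ we have $y_{a,b}^{\,b-a}\asymp x_{a+1}\cdots x_b$ on $T_a\cap T_b$.
\end{lemma}

\begin{proof}
Order the positive coordinates as $t_1\ge\dots\ge t_k$, and let $c_j$ be the maximum of $a$ and the depths of the first $j$ vertices. Then $x_c=t_j$ for $c_{j-1}<c\le c_j$. The estimate follows from \eqref{Eqn:norm}, \eqref{Eqn:degree}, Theorem \ref{Thm:pure}(2) and homogeneity.

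A positive concave function on the interior of a polyhedral cone extends continuously to the cone \cite[Thm.~10.3]{Roc70}. So it suffices to prove that $f(N_1+tN_2)\to f(N_1)$ as $t\to0^+$, where $N_2$ is interior and $N_1$ is a boundary point in the domain of $f$.

Choose a grading $H$ of $W(N_1)$ on $E$. For $s=\sqrt t$, put
\[
N(s)=t^{-1}s^{-H}(N_1+tN_2)s^H,\qquad e(s)=s^{-d}s^{-H}e,\qquad e^\vee(s)=s^{-d}e^\vee\circ s^H .
\]
Then $f(N_1+tN_2)=|e^\vee(s)(w(s))|$ for any solution of $N(s)^dw(s)=e(s)$. As $s\to0$, the three quantities tend to $\bar N_1+\bar N_2$, $\bar e$ and $\bar e^\vee$. Here bars denote the induced objects on $\gr^{W(N_1)}E$, with $\bar N_1$ of degree $-2$ and $\bar N_2$ of degree $0$.

The elements $\bar N_1$ and $\bar N_2$ lie in commuting $\mathfrak{sl}_2$-triples. By Theorem \ref{Thm:Kashiwara}(1), their sum therefore has the same Jordan type as $N_1+tN_2$. So $N(s)^d$ has constant rank, and $w(s)$ can be chosen continuously at $s=0$. The limit of $f$ is $|\bar e^\vee(\bar w)|$ for any solution $\bar w$ at $s=0$. Take $\bar w=\bar N_1^{-d}\bar e\in\gr_d$, which is a solution because $\bar N_2$ kills it. This gives $f(N_1)$.
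\end{proof}

\subsection{Gluing the model functions}\label{Sec:glue}

\begin{prop}\label{Prop:phi}
There is a continuous function $\varphi$ on $\{t_0>0\}\subset T^+$ with the following property. Near each point, on the locus of the same depth as that point, $\varphi$ is the minimum of finitely many model functions. In particular $\varphi$ is strictly concave on each cone.
\end{prop}

\begin{proof}
By descending induction on $a\ge a_0$, we construct continuous functions $\varphi_a\asymp\sqrt{x_{a+1}}$ on $T_a$. Where $x_{a+1}>0$, the function $\varphi_a$ will locally be the minimum of finitely many functions
\[
f_b=c_b\sqrt{y_{a,b}}+c_b'\varphi_b\qquad(b>a,\ c_b,c_b'>0).
\]
Then $\varphi=\sqrt{y_{0,a_0}}+\varphi_{a_0}$ has the required property, and strict concavity follows from Lemma \ref{Lem:model}.

Start with $\varphi_n=0$. In the inductive step we put $\varphi_a=0$ where $x_{a+1}=0$. To lighten notation, shift the indices so that $a=0$, and work on the set $x_1>0$. For constants $q_1<\dots<q_n$ put
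\[
\eta_j=\tfrac12\log x_j,\qquad z_j=\eta_j+q_j,\qquad \mu_b=\tfrac1b(z_1+\dots+z_b).
\]
These take values in $[-\infty,\infty)$, and are $-\infty$ for the index $n+1$. By Lemma \ref{Lem:cont} and induction, there is a constant $C>0$, independent of the $q_j$, such that for suitable $c_b,c_b'$
\[
\big|\log f_b-\max(\mu_b+Cb,\ z_{b+1})\big|\le C/3 .
\]
Choose the $q_j$ from the top down so that
\begin{equation}\label{Eqn:q}
\tfrac1n(q_{b+1}-q_b-1)>q_n-q_{b+1}+C(n+1).
\end{equation}

Let $R_b$ be the closed set defined by $\mu_b\ge\mu_j$ for $j<b$ and $\eta_{b+1}\le\eta_b-1$. It lies in $T_b$. Define
\[
\varphi_a(x)=\min\{f_b(x):x\in R_b\}.
\]
Call $b$ a \emph{peak} at $x$ if $\mu_b\ge\mu_j$ for all $j\le b+1$. At a peak we have $z_{b+1}\le\mu_b\le z_b$. Hence $x\in R_b$ and $\log f_b\le\mu_b+Cb+C/3$. An index maximizing $\mu$ is a peak, so the $R_b$ cover. Since $\mu_b\ge\mu_1$ on $R_b$, we also get $\varphi_a\asymp\sqrt{x_1}$.

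We claim that $f_b$ is not minimal at $x\in R_b$ if one of the inequalities defining $R_b$ is an equality. If $\mu_j=\mu_b$ with $j<b$, then $j$ is a peak and
\[
\log f_j\le\mu_b+Cj+C/3<\log f_b.
\]
Suppose instead that $\eta_{b+1}=\eta_b-1$. As $z_b\ge\mu_b$, we have $z_{b+1}\ge\mu_b+q_{b+1}-q_b-1$. So $\mu_{b+1}>\mu_b$, and an index $j$ maximizing $\mu$ is larger than $b$. For $i>b$ we have $z_i\le z_{b+1}+q_n-q_{b+1}$. Averaging and using \eqref{Eqn:q} gives $\mu_j<z_{b+1}-C(n+1)$. Therefore $\log f_j<z_{b+1}-C/3\le\log f_b$, which proves the claim.

Thus $x$ is interior to $R_b$ for each $b$ attaining the minimum at $x$. Near $x$, the function $\varphi_a$ is the minimum of these $f_b$, and it is continuous.
\end{proof}

\subsection{Piecewise linear approximation}\label{Sec:PL}

\begin{lemma}\label{Lem:hull}
Let $\varphi$ be a continuous function on a finite complex of rational polytopes in a Euclidean space, strictly concave on each cell. There is a continuous function $\bar\varphi$, concave and rational piecewise affine on each cell, with the following property. Let $\lambda$ be an affine function which agrees with $\bar\varphi$ on a nonempty open subset of a cell $\pi$. Then:
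\begin{enumerate}
\item the minimum $\eta$ of $\lambda-\varphi$ on $\pi$ is positive, and is attained at a point $x\in\pi^\circ$;
\item if $\lambda'$ is an affine extension of $\lambda$ to a cell $\pi'>\pi$ with $\lambda'-\eta\ge\varphi$, then $\lambda'>\bar\varphi$ on $\pi'\setminus\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strict concavity at midpoints and compactness, for each $r>0$ there is $\omega(r)>0$ such that, for every affine function $\lambda\ge\varphi$ on a cell and all points $z,z'$ of that cell,
\begin{equation}\label{Eqn:gap}
|z-z'|\ge r\ \Longrightarrow\ (\lambda-\varphi)(z)+(\lambda-\varphi)(z')\ge\omega(r).
\end{equation}

We mark finitely many rational points with rational heights, and take their concave envelope on each cell. Suppose this has been done on the $(k-1)$-skeleton, with $\bar\varphi>\varphi$ there. For a $k$-cell $\pi$, let $C_\pi$ be the set on which the envelope of the marked boundary points is $\le\varphi$. It is a compact subset of $\pi^\circ$. For $k=0$ put $C_\pi=\pi$.

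Choose $r_k$ such that each $C_\pi$ has distance $>3r_k$ from every cell not containing $\pi$. Choose $0<\epsilon_k<\epsilon_{k-1}$ with $2\epsilon_k<\omega(r_k)$ and with $\epsilon_k<\bar\varphi-\varphi$ on the $(k-1)$-skeleton. By compactness, we can mark finitely many points $z\in\pi$ within $r_k$ of $C_\pi$, with heights in $(\varphi(z),\varphi(z)+\epsilon_k)$, so that the new envelope exceeds $\varphi$ on $\pi$. This does not change the envelope on the boundary.

Let $\lambda$ be as in the statement, with $k=\dim\pi$. The marked points on the graph of $\lambda$ affinely span $\pi$. Suppose two of them are interior to cells $\rho\not\subset\rho'$, with $j=\dim\rho\le\dim\rho'$. Then they have distance $>r_j$, which contradicts \eqref{Eqn:gap} because $2\epsilon_j<\omega(r_j)$. So these cells form a chain, and one of the points, say $z$, lies in $\pi^\circ$. By \eqref{Eqn:gap}, the minimum point $x$ is within $r_k$ of $z$. This proves (1).

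For (2), we check that $\lambda'$ lies strictly above each marked point $z'\in\pi'\setminus\pi$. Let $z'$ be interior to a $j$-cell. If $j>k$, this follows from $\eta>\epsilon_j$. If $j\le k$, then $|z'-x|>r_j$, and \eqref{Eqn:gap} applied to $\lambda'-\eta$ gives $(\lambda'-\varphi)(z')>\epsilon_j$.
\end{proof}

\begin{prop}\label{Prop:h}
There is a function $h$ on $T$, concave and rational piecewise linear on each cone, with the following property. Let $\Sigma'$ be the stable refinement of $\Sigma$ into the domains of linearity of $h$, and let $\tau'\in\Sigma'$, $\tau\in\Sigma$ satisfy $\tau'^\circ\subset\tau^\circ$. Then there is a positive linear combination $\ell$ of differentials of model functions at interior points of $\tau^+$ such that, for every cone $\sigma\ge\tau$ of $T$ of the same depth as $\tau$,
\[
\ell\ge t_0+h\quad\text{on }\sigma^+,\qquad\text{with equality exactly on }\tau'^+ .
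\]
\end{prop}

\begin{proof}
Apply Lemma \ref{Lem:hull} to the function $\varphi$ of Proposition \ref{Prop:phi} on $\{1\le t_0\le2,\ \sum t_v\le1\}\subset T^+$. Choose a rational point $p$ interior to the edge $[1,2]\times\{0\}$ near which $\bar\varphi$ is affine along that edge. All affine pieces through $p$ have the same slope $c$ along the edge. We have $c>0$ by Lemma \ref{Lem:hull}(1), because $\varphi$ is a multiple of $\sqrt{t_0}$ there. So near $p$ we can write $\bar\varphi=\mathrm{const}+c(t_0+h)$, with $h$ homogeneous on $T$.

A maximal domain of linearity of $h$ in $\tau$ comes from an affine piece $\lambda$ on the cell cut out by $\tau^+$. By Lemma \ref{Lem:hull}(1), its linear part is a supergradient of $\varphi$ at an interior point $x$. It is therefore a convex combination of the differentials of the model functions which attain the minimum at $x$.

The same combination is a supergradient at $x$ on every $\sigma^+$ as in the statement. By Lemma \ref{Lem:hull}(2), it is $\ge c(t_0+h)$ on $\sigma^+$, with equality exactly over the given domain of linearity. Now average over the maximal domains in $\tau$ that contain $\tau'$, whose intersection is $\tau'$, and divide by $c$.
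\end{proof}

% ---------------------------------------
\section{Projectivity of the completion}\label{Sec08}
% ---------------------------------------

Take $\Sigma$ from Theorem \ref{Thm:fan}, refining the prescribed subdivisions, and let $\cT$ be the CMCX defined by $\Sigma'$. Construct $X$ and $Y$ from $\Sigma'$. Let $\cL$ be the $\bQ$-line bundle on $Y$ given by
\[
\cL=\Theta-\sum_jh(N_j)Z_j .
\]

\subsection{Subvarieties on which the Griffiths bundle is trivial}\label{Sec:fibers}

\begin{prop}\label{Prop:fiber}
If $\Lambda$ is numerically trivial on an irreducible closed subspace $Y_1\subset Y$, then $\cL$ is ample on $Y_1$.
\end{prop}

\begin{proof}
We use induction on $d=\dim Y_1>0$. Choose a smooth projective variety $A$ with a map to $X$ such that $A\to Y_1$ is surjective and generically finite. Let $\tau'\in\Sigma'$ be the cone at the generic point of $A$, and take $\tau$ and $\ell$ from Proposition \ref{Prop:h}. Put $M=M(\tau)$, and let $\tilde\fz$ be the centralizer of $\tau^+$.

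\medskip
\noindent\textit{Step 1: the limit variation.}
Choose nonzero rational sections $s_j$ of $\mathcal O(Z_j)|_A$, taking the canonical section when $A$ does not map into $Z_j$. Choose also a nonzero rational section $s_0$ of $-\Theta|_A$; this means a section of a multiple, with orders of vanishing divided accordingly. By Theorem \ref{Thm:Kashiwara}, these sections define an admissible limit variation $(M,\tilde F)$, with $\tilde F\in\cD$, on a dense open subset $A^\circ$. We may assume that its complement is an SNC divisor. The monodromy centralizes $\tau^+$, by Section \ref{Sec:theta}. On a smooth projective curve $C\to A$ meeting $A^\circ$, the monodromy logarithm at a point $p$ is
\begin{equation}\label{Eqn:Np}
N_p=\ord_p(s_0)N_0+\sum_j\ord_p(s_j)\tilde N_j .
\end{equation}

The bundle $\Lambda|_A$ is the Griffiths bundle of $\gr^MV$. So this variation has flat Hodge filtration and finite monodromy, which is trivial by neatness. It follows that the monodromy of the limit variation lies in $\exp M_{-1}\tilde\fz$. By the description of the tangent space after \eqref{Eqn:kernel}, $\tilde F$ moves in a single orbit of $\exp M_{-1}\tilde\fz_\bC$.

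Each $N_p$ acts trivially on $\gr^M$. By Theorem \ref{Thm:Kashiwara}(1), the cone of $\Sigma$ at any point of $A$ therefore has the same depth as $\tau$, and $N_p\in M_{-2}$.

Modulo $M_{-2}$, the differential of $\tilde F$ is thus a holomorphic $1$-form $\xi$ on all of $A$, with values in the $(-1,0)$-part of $\gr^M_{-1}\tilde\fz$. The monodromy homomorphism $\alpha:H_1(A,\bQ)\to\gr^M_{-1}\tilde\fz$ is real and is congruent to the periods of $\xi$ modulo $F^0$. Hence it is given by $\xi+\bar\xi$, and it is a morphism of Hodge structures. Let $\mathrm{alb}:A\to J$ be the map to the quotient of the Albanese variety defined by $\ker\alpha$. By Lemma \ref{Lem:model}, the form
\[
\omega=i\sum_{k,l}\ell(i[X_k,\bar X_l])\,dw_k\wedge d\bar w_l,\qquad\text{where }\xi=\sum_kX_k\,dw_k,
\]
is the pullback of a translation invariant K\"ahler form on $J$.

\medskip
\noindent\textit{Step 2: the degree formula.}
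Extend $\ell$ to a function on $T^+$ which is linear on each cone, by giving it the value zero at the remaining vertices. Note that $\ell(N_0)=1$. On $X$ we have $\cL=\cL_\ell+R$, where
\[
\cL_\ell=\Theta-\sum_j\ell(\tilde N_j)Z_j,\qquad R=\sum_j\big(\ell(\tilde N_j)-h(N_j)\big)Z_j .
\]
By Proposition \ref{Prop:h} and Step 1, $R|_A$ is an effective $\bR$-divisor. Its support is exactly the locus where the cone of $\Sigma'$ is larger than $\tau'$.

Let $C$ be as above, and write $\xi=X\,dw$ on it. On the universal cover of the punctured curve, choose a smooth equivariant map $g$ to $\exp M_{-1}\tilde\fz_\bR$ which equals $\exp(\theta N_p/2\pi)$ near each puncture, $\theta$ being the angular coordinate. Write $g^{-1}dg=\beta_1+\beta_2$ modulo $M_{-3}$, with $\beta_k$ of weight $-k$. Then $\beta_1$ is cohomologous to $\xi+\bar\xi$ on $C$, and $d\beta_2=-\beta_1\wedge\beta_1$. Stokes' formula gives
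\[
\sum_pN_p=\int_C[X,\bar X]\,dw\wedge d\bar w\qquad\text{in }\gr^M_{-2}\tilde\fz .
\]
By \eqref{Eqn:dlog}, the functional $\ell$ on $\gr^M_{-2}\tilde\fz$ agrees with the function $\ell$ on the cone at each $p$. Applying it and using \eqref{Eqn:Np}, we get
\[
\cL_\ell\cdot C=-\sum_p\ell(N_p)=\int_C\omega .
\]
Curves meeting $A^\circ$ span the space of curve classes, so the equality of the outer terms holds for all curves. Hence $\cL_\ell-\epsilon\,\mathrm{alb}^*H$ is nef on $A$, for $H$ very ample on $J$ and small $\epsilon>0$.

\medskip
\noindent\textit{Step 3: $R|_A$ and $\xi$ do not both vanish.}
Suppose they do. Then all local monodromy logarithms lie in $\langle\tau'^+\rangle$. Put $\fm=M_{-1}\tilde\fz/\langle\tau'^+\rangle$. By \eqref{Eqn:local}, the class of $\tilde F$ is an equivariant horizontal holomorphic map from the universal cover of the compact manifold $A$ to $\exp\fm_\bC/\exp F^0\fm$. It is constant modulo $M_{-2}$.

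Suppose it is constant modulo $M_{-k}$, with $k\ge2$. The monodromy then lies in $\exp M_{-k}\fm$, because $F^0\fm$ has no nonzero real element. Modulo $M_{-k-1}$, the differential is a holomorphic form on $A$ with values in $\fm^{-1,1-k}$. Its periods are congruent modulo $F^0$ to real elements of $\gr_{-k}^M\fm$. These elements lie in $F^{-1}\cap\bar F^{-1}$, which is $\fm^{-1,-1}$ for $k=2$ and zero for $k>2$. So the periods are real, and the form vanishes.

By induction the map is constant. Then $\nu$ is constant on $A$, which contradicts $d>0$.

\medskip
\noindent\textit{Step 4: conclusion.}
By induction $\cL$ is ample on every proper closed subspace of $Y_1$. In particular it is nef on $Y_1$ if $d\ge2$. Step 2 gives
\[
\cL^d\cdot A\ \ge\ \cL^{d-1}\cdot R|_A+\epsilon\,\cL^{d-1}\cdot\mathrm{alb}^*H,
\]
and both terms on the right are nonnegative.

The locus in $Y_1$ where the cone is larger than $\tau'$ is locally the zero set of a character in a chart. If $R|_A\ne0$, it therefore has a component mapping onto a divisor of $Y_1$, and the first term is positive. If $\xi\neq0$, take a divisor in $|\mathrm{alb}^*H|$ through a point where $A\to Y_1$ is quasi-finite. It has a component mapping onto a divisor, so the second term is positive. The Nakai--Moishezon criterion finishes the proof.
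\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}

We first show that for every irreducible closed $Y_1\subset Y$, the class $\cL+m\Lambda$ is big on $Y_1$ for $m\gg0$. Choose $A\to Y_1$ as above. Apply Theorems \ref{Thm:fan} and \ref{Thm:analytic} to the variation $\gr^MV$ on a dense open subset of $A$. After modifying $A$, we obtain a surjection $g:A\to Y_A$ onto a Moishezon space such that $\Lambda|_A$ is the pullback of the Griffiths bundle of $Y_A$. The latter is big, as one sees on a subvariety of $A$ which is generically finite over $Y_A$.

On the fibers of $g$ the bundle $\Lambda$ is trivial. By Proposition \ref{Prop:fiber}, $\cL$ is big on the components of a general fiber. The sum of a relatively big class and a large multiple of the pullback of a big class is big, which proves the claim.

Next we show by Noetherian induction that $\cL+m\Lambda$ is ample on every closed subspace $Y_1$ for $m\gg0$. We may assume that $Y_1$ is irreducible. On a projective modification of $Y_1$, write $\cL+m_0\Lambda$ as the sum of an ample and an effective $\bQ$-divisor. Let $Y_2\subsetneq Y_1$ be a closed subspace containing the images of the effective part and of the exceptional locus.

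Since $\Lambda$ is nef, $\cL+m\Lambda$ is big on every subvariety not contained in $Y_2$, for all $m\ge m_0$. It is ample on $Y_2$ for $m\gg0$ by induction. So it is nef and big on every subvariety, and ample by the Nakai--Moishezon criterion.

Thus $Y$ is projective, and so is its finite quotient $\olwp=Y/(\Gamma/\Gamma')$. The map $X\to\olwp$ factors through $\olphi$, which is therefore continuous. It is holomorphic on $B$, hence on $\olB$, and it is algebraic by GAGA. Taking invariants of a finite group is exact, so the locus $\tau=0$ in $\olwp$ is the reduced subspace $\wp$ of $\Gamma\bs D$. Together with Theorem \ref{Thm:analytic}, this proves (1), (2) and (3). \qed

\begin{proof}[Proof of Corollary \ref{Cor:functorial}]
Choose $\hat B_1$ so that $f$ extends to a morphism $\hat B_1\to\olB_2$, and apply Theorem \ref{Thm:main}. For $b\in\olB_1$, by \eqref{Eqn:pullback}, the given maps take $\tau_b^\circ$ into $\tau_{f(b)}^\circ$ and $\cZ_b$ into $\cZ_{f(b)}$. By Proposition \ref{Prop:weak} for $\Phi_2$, the map $\olphi_2\circ f$ factors through $\olwp_1$ as a map of sets. At compatible neat levels, it is given in the charts by a toric morphism and the map $\check D_1\to\check D_2$. So it is holomorphic, and hence algebraic.
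\end{proof}

% ---------------------------------------
\section{On the existence of stable fans}\label{Sec09}
% ---------------------------------------

It remains to prove Theorem \ref{Thm:fan}. The only Hodge-theoretic input is Lemma \ref{Lem:finite}, whose proof did not involve a fan.

\subsection{An invariant partition}

\begin{lemma}\label{Lem:partition}
Let $K'\subset K$ be a finite union of cones which is saturated for $\sim$. Let $\cC$ be a finite set of cones containing the $\sigma_\alpha$. Then $K'$ has a finite partition into \emph{cells}, each the relative interior of a cone containing no line, such that:
\begin{enumerate}
\item the closure of a cell, and the intersection of $K'$ with a member of $\cC$, are unions of cells;
\item if $c$ is a cell, $\gamma\in S$ and $\gamma c\cap K\neq\emptyset$, then $\gamma c$ is a cell.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $d=\dim K'$, the case $d=0$ being clear. Choose a fan with support $K'$ in which the intersections of $K'$ with the members of $\cC$, and with the sets $\gamma^{-1}K$ for $\gamma\in S$, are unions of cones. Let $K_1$ be the union of its cones of dimension $<d$. Say that a word in $S$ is \emph{defined} at $N$ if applying its letters successively keeps $N$ in $K$, and hence in $K'$.

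Suppose $\gamma\in S$, and that $N$ and $\gamma N$ are interior to $d$-dimensional cones $c$ and $c'$ of the fan. Then $\gamma c\subset K'$ and $c'^\circ$ is open in $K'$, so $\gamma\langle c\rangle=\langle c'\rangle$. By Lemma \ref{Lem:finite}, the trajectories avoiding $K_1$ therefore induce only a finite set $\mathcal U$ of linear maps between spans of $d$-dimensional cones.

Considering the last point of a trajectory which lies in $K_1$, we see that the saturation of $K_1$ is contained in the union of $K_1$ and the images of $SK_1$ under $\mathcal U$. This is a finite union of cones of dimension $<d$. So we can cut the interiors of the $d$-dimensional cones by finitely many rational hyperplanes into open \emph{chambers} which avoid the saturation of $K_1$.

A word which is defined at one point of a chamber is defined on the whole chamber. Indeed, by induction on its length, each successive image of the chamber is connected and avoids $K_1$. It thus lies in one open $d$-dimensional cone, on which the next letter is defined everywhere or nowhere.

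Call $N$ \emph{general} if all points equivalent to it lie in chambers. For such $N$ put
\[
c(N)=\bigcap_{w\text{ defined at }N}w^{-1}(\text{the chamber containing }wN).
\]
Only finitely many different sets occur in these intersections, because $\mathcal U$ is finite. If $N'\in c(N)$, the same words are defined at $N'$ and lead to the same chambers. So $N'$ is general and $c(N')=c(N)$. The sets $c(N)$ thus partition the general points into finitely many open convex cells satisfying (2).

The complement $K''$ of the general points in $K'$ is closed, saturated and rational polyhedral. It lies in the union of $K_1$ and the preimages of the cutting hyperplanes under $\mathcal U$, so it has dimension $<d$. Apply the induction hypothesis to $K''$, after adding the closures of the cells $c(N)$ to $\cC$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:fan}}

Apply Lemma \ref{Lem:partition} to $K$, with $\cC$ consisting of the given cones and all the $\sigma_b$. For a nonzero cell $c$, let $v_c\in c$ be the sum of the generators of the extremal rays of $\bar c$ which are primitive in $\fg\cap\End V_\bZ$. Let $\Sigma$ consist of the cones spanned by $v_{c_1},\dots,v_{c_k}$, for all chains of nonzero cells with $\bar c_1\subsetneq\dots\subsetneq\bar c_k$.

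Each $\bar c$ is the join of the ray through $v_c$ with its boundary, which is a union of cells. By induction on dimension, $\Sigma$ is therefore a simplicial fan with support $K$ which refines the partition.

The interior of the cone $\tau$ attached to a chain lies in $c_k$. Suppose $\gamma\in S$ and $\gamma\tau^\circ$ meets $K$. Then $\gamma c_k$ is a cell, so $\gamma\bar c_k\subset K$, and every $\gamma c_i$ is a cell. Since $\gamma v_{c_i}=v_{\gamma c_i}$, we get $\gamma\tau\in\Sigma$. Hence $\Sigma$ is stable. \qed

\end{document}
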